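# ON THE SINGULARITIES OF SEVERI VARIETIES OF SURFACES IN $\mathbf P^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be any smooth surface of degree $d\ge 12$ in $\mathbf P^3$, and let $V_{n,\delta}(S)$ be the Severi variety of irreducible curves with $\delta$ nodes in $|\mathcal O_S(n)|$. We show that, up to smooth factors, every reduced singularity defined over $\mathbf Q$ occurs on $V_{n,\delta}(S)_{\rm red}$ for suitable $n$ and $\delta$. We also determine the scheme structure of $V_{n,\delta}(S)$ at the curve cut out by a general projection of any smooth, sufficiently positively embedded surface. Its local equations are the squares of equations for the deformation space of the projection, one for each pinch point.

## Introduction

The irreducible curves with $\delta$ nodes in a complete linear system on a smooth surface form a locally closed subscheme of that system, called a *Severi variety*. Near a given curve it is defined by $\delta$ equations, one for each node. Severi proved that in the plane these equations are always independent, so that the variety is smooth of codimension $\delta$. The same holds on del Pezzo and K3 surfaces (see [T1], [T2]), hence on all smooth surfaces of degree $d\le4$ in $\mathbf P^3$.

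On a surface of general type the equations may be dependent, and two local questions arise:

(i) *the smoothness problem*: for which numbers of nodes is the Severi variety smooth?

(ii) *the singularity problem*: which singularities can it have in the remaining cases?

For a smooth surface $S\subset \mathbf P^3$ of degree $d\ge5$ and $n$ large, Chiantini and Sernesi [CS] proved that $V_{n,\delta}(S)$ is smooth of codimension $\delta$ if $\delta<nd(n-2d+8)/4$. They also gave examples on quintics where the nodes impose dependent conditions. Chiantini and Ciliberto [CC] obtained components of dimension larger than expected by cutting $S$ with cones over nodal plane curves. The poor behaviour of Severi varieties on surfaces of general type is also pointed out in [DS]. To our knowledge, problem (ii) has not been answered for any surface of degree $d\ge5$.

More is known when cusps are allowed. Wahl [W] found an obstructed family of plane curves with nodes and cusps. Vakil [V] proved that these families satisfy *Murphy's law*: up to smooth factors, they have all singularities of finite type over $\mathbf Z$. His curves are branch curves of projections of surfaces, and by Severi's theorem the cusps cannot be dispensed with.

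In this paper we show that nodes are enough on a surface of large degree, and that the surface can be fixed arbitrarily in advance. Our main result is theorem 3.1: *if $S$ is any smooth surface of degree $d\ge12$ in $\mathbf P^3$, then every reduced singularity defined over $\mathbf Q$ occurs, up to smooth factors, on the reduced scheme underlying some Severi variety of $S$.*

As in [CC], we cut $S$ with a surface which is singular along a curve. In our case this is the image of a general projection $f:Y\to\mathbf P^3$ of a smooth surface. Its degree has to be much larger than $d$, so there is no evident reason for a nodal deformation of the resulting curve $C$ to come from a deformation of $f$. To first order this is in fact false. Theorem 3.2 measures the difference exactly: there are power series $\epsilon_1,\dots,\epsilon_\tau$, one for each pinch point, such that the deformation space of $f$ and the Severi variety at $C$ are defined respectively by

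$$\epsilon_1=\dots=\epsilon_\tau=0\qquad\text{and}\qquad \epsilon_1^2=\dots=\epsilon_\tau^2=0 .$$

Theorem 3.1 then follows from Vakil's theorem on deformations of surfaces.

The deformation theory of surfaces with ordinary singularities, including the role of the pinch points in its tangent space, goes back to Kodaira [K]. Nilpotents contributed by isolated singular points are familiar in moduli of surfaces from [BW] and [Ca].

In §1 we construct the curves and prove the cohomological facts we need. In §2 we classify the deformations of a punctured neighbourhood of a pinch point. In §3 we use the residue theorem to show that their obstructions can be read on the curve, and we prove the two theorems.

Two questions remain open. *Does theorem 3.1 hold for $5\le d\le11$? Does every singularity occur on the Severi varieties of a fixed surface without passing to the reduced structure?*

## 0. Notation

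We work over $\mathbf C$ and in the classical topology. For projective varieties and their infinitesimal deformations this makes no difference, by GAGA.

$S$ is a smooth surface of degree $d\ge12$ in $\mathbf P^3$, with equation $F=0$.

$V_{n,\delta}=V_{n,\delta}(S)$ is the scheme of irreducible curves in $|\mathcal O_S(n)|$ with $\delta$ nodes and no other singularity. At the $i$-th node of such a curve, the universal curve has a local equation $xy=t_i$, where $t_i$ is a function on the linear system. The scheme $V_{n,\delta}$ is locally defined by $t_1=\dots=t_\delta=0$ (see [W] and [S], §4.7).

$R$ and $R'$ are local Artin $\mathbf C$-algebras with residue field $\mathbf C$. A *small extension* is a surjection $R'\to R$ whose kernel $J$ is killed by the maximal ideal $\mathfrak m_{R'}$.

A *singularity defined over* $\mathbf Q$ is the germ at the origin of a subscheme of $\mathbf C^r$ defined by polynomials with rational coefficients. Two germs have *the same type* if their completed local rings become isomorphic after adjoining finitely many power series variables to each.

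$\operatorname{Def}_f$ is the functor of deformations of a map $f$, with variable source and fixed target.

Let $\varphi:M\to T$ be an immersion of complex manifolds, not necessarily injective, with $\dim T=\dim M+1$ and normal bundle $N_\varphi$. We will use the following standard description of its deformations. An element $\xi\in\operatorname{Def}_\varphi(R)$ is a locally principal sheaf of ideals in $\varphi^{-1}\mathcal O_T\otimes R$ which reduces to the kernel of $\varphi^{-1}\mathcal O_T\to\mathcal O_M$. The quotient by this ideal is the structure sheaf of the deformed source.

Along a small extension, $\xi$ always lifts locally. If $(g)$ is a local lifting, the others are $(g+h)$ with $h\in\varphi^{-1}\mathcal O_T\otimes J$, and they depend only on $h|_M$. The *difference* between $(g+h)$ and $(g)$ is the section $\theta$ of $N_\varphi\otimes J$ such that $dg(\theta)=-h|_M$. Thus the local liftings form a torsor under $N_\varphi\otimes J$, with class
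$$o(\xi)\in H^1(M,N_\varphi)\otimes J .$$
A global lifting exists if and only if $o(\xi)=0$. In that case the global liftings form a torsor under $H^0(M,N_\varphi)\otimes J$.

## 1. Nodal Curves Cut Out by General Projections

Let $Y$ be a smooth connected projective surface with canonical class $K$. We say that a very ample divisor $A$ on $Y$ is *sufficiently ample* if $h^0(A)\ge4$ and
$$H^i(Y,\mathcal F(kA))=0\quad\text{for all } i\ge1,\ k\ge1,\quad \mathcal F=\mathcal O_Y,\ \mathcal O_Y(-2K),\ T_Y(-2K).\tag{1}$$
By Serre's vanishing theorem, all large multiples of an ample divisor are sufficiently ample.

Fix such an $A$, and let $f:Y\to\mathbf P^3$ be given by four general sections of $\mathcal O_Y(A)$. By the general projection theorem ([GH], ch. 4, §6), $f$ is the normalization of a surface $X$ of degree $n=A^2$ with *ordinary singularities*. This means that at each singular point $X$ has one of the analytic equations
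$$xy=0,\qquad xyz=0,\qquad y^2-x^2z=0 .$$
The points of the last kind are the *pinch points*. Over each of them there is one point $p\in Y$, with local coordinates $u,v$ such that
$$f(u,v)=(x,y,z)=(u,\ uv,\ v^2).\tag{2}$$
Let $\Sigma\subset Y$ be the finite set of these points and let $\tau$ be its order. The restriction $f^\circ$ of $f$ to $Y^\circ=Y-\Sigma$ is an immersion.

Put
$$L=\mathcal O_Y(K+4A)=\mathcal Hom(\Lambda^2T_Y,\ f^*\Lambda^3T_{\mathbf P^3}).$$
Exterior product with $\Lambda^2df$ defines a map $\lambda:f^*T_{\mathbf P^3}\to L$. The coordinates (2) trivialize $L$ near $p$, and in this trivialization
$$\lambda(\theta)=2v^2\theta_x-2v\,\theta_y+u\,\theta_z .\tag{3}$$
Hence the image of $\lambda$ is $\mathcal I_\Sigma\otimes L$. Its kernel is reflexive and agrees with $T_Y$ on $Y^\circ$, so we have an exact sequence
$$0\to T_Y\to f^*T_{\mathbf P^3}\to\mathcal I_\Sigma\otimes L\to0 .\tag{4}$$
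In particular $N_{f^\circ}=L|_{Y^\circ}$.

**Proposition 1.1.** *The curve $C=X\cap S$ is irreducible and nodal, with*
$$\delta=\frac d2\,(n^2-4n-A\cdot K)$$
*nodes. Its normalization is $\Gamma=f^{-1}(S)\subset Y^\circ$, and the immersion $\nu:\Gamma\to S$ has normal bundle $L|_\Gamma$.*

*Proof.* Apply Kleiman's transversality theorem [Kl] to the action of $PGL_4$. Since $f$ is general, $S$ avoids the triple points and the pinch points of $X$, and it is transversal to the smooth locus and to the double curve $D$ of $X$. So $\Gamma\in|dA|$ is smooth, and the singularities of $C$ are nodes at the $d\cdot\deg D$ points of $S\cap D$. The curve $\Gamma$ is ample, hence connected. The genus formula for a general plane section of $X$ gives $2\deg D=n^2-4n-A\cdot K$. The last assertion follows from the transversality of $f$ and $S$. ∎

**Proposition 1.2.** *The completed local ring of $V_{n,\delta}$ at $C$ prorepresents $\operatorname{Def}_\nu$.*

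*Proof.* A deformation of $\nu$ over $R$ gives a deformed equation for each local branch of $C$. Multiplying the two equations at each node, we get a relative Cartier divisor on $S\times\operatorname{Spec}R$. It is an $R$-point of $|\mathcal O_S(n)|$ because $H^1(\mathcal O_S)=0$. It lies in $V_{n,\delta}$ because the two factors at a node are relative local coordinates.

Conversely, an $R$-point of $V_{n,\delta}$ centred at $C$ has an equation $x'y'=0$ at each node, and the ideals $(x')$, $(y')$ deform the two branches. These ideals are determined by the divisor. Indeed they are determined away from the node, and a section of $\mathcal O_S\otimes R/(x')$ which vanishes away from the node is zero. The two constructions are inverse to each other. ∎

The hypothesis $d\ge12$ is needed for part (b) of the next proposition.

**Proposition 1.3.** *(a) One has $H^1(Y,L)=0$, and the restriction $H^0(Y^\circ,L)\to H^0(\Gamma,L|_\Gamma)$ is an isomorphism.*

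*(b) For each $p\in\Sigma$ there is a section $s_p\in H^0(Y,\mathcal O_Y((d-4)A))$ which vanishes to order at least two at every point of $\Sigma-\{p\}$ and satisfies, in the coordinates (2),*
$$s_p(p)=0,\qquad \frac{\partial s_p}{\partial v}(p)\ne0 .$$

*Proof.* (a) The first assertion is Kodaira's vanishing theorem. By Hartogs' theorem $H^0(Y^\circ,L)=H^0(Y,L)$. Moreover $L(-\Gamma)=\mathcal O_Y(K-(d-4)A)$ has no $H^0$ and no $H^1$, by Serre duality and (1).

(b) Put $M=(d-11)A-2K$. As $d\ge 12$, condition (1) gives
$$H^1(\mathcal O_Y(M+A))=H^2(\mathcal O_Y(M))=H^2(T_Y(M))=0 .$$
The Euler sequence then gives $H^1(f^*T_{\mathbf P^3}(M))=0$. Twisting (4) by $M$, we find
$$H^1\big(\mathcal I_\Sigma((d-7)A-K)\big)=0 .$$
Therefore some section $a$ of $\mathcal O_Y((d-7)A-K)$ vanishes on $\Sigma-\{p\}$ and not at $p$.

The bundle $T_{\mathbf P^3}(-1)$ is globally generated, so by (4) the sheaf $\mathcal I_\Sigma(K+3A)$ is globally generated too. It thus has a section $r$ with $\partial r/\partial v\,(p)\neq0$. Take $s_p=ar$. ∎

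## 2. Deformations Around a Pinch Point

In this section we fix $p\in\Sigma$ and the coordinates (2), and we trivialize $L$ as in (3). Let $B$ be a small bidisc centred at $p$, which we shrink whenever necessary. The punctured bidisc $B^*=B-\{p\}$ is covered by the Stein open sets
$$B_1=\{u\ne0\},\qquad B_2=\{v\ne0\}.$$
We denote by $\omega_p\in H^1(B^*,L)$ the class of the Čech cocycle $1/(uv^2)$. Laurent expansion shows that $\omega_p\neq0$, however small $B$ is.

Put $G=y^2-x^2z$. By (3) we have $dG(\theta)=-u\lambda(\theta)$ along $f$. On $B_1$ this gives the following rule, for a small extension with kernel $J$:

$(*)$ *adding a term $h$ with coefficients in $J$ to an equation which deforms $G$ changes the deformation by the section $h/u$ of $L\otimes J$.*

For $e\in\mathfrak m_R$, consider the deformations of $f|_{B_1}$ and $f|_{B_2}$ given by the ideals
$$\big(G+2ex\big)\ \text{ on }B_1,\qquad \Big(y-\sqrt z\,\big(x-\tfrac ez\big)\Big)\ \text{ on }B_2.\tag{5}$$
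Here $\sqrt z$ is the section of $f^{-1}\mathcal O_{\mathbf P^3}$ over $B_2$ which has square $z$ and pulls back to $v$. On $B_1\cap B_2$ the conjugate factor $y+\sqrt z\,(x-e/z)$ is a unit, since its reduction pulls back to $2uv$. So on $B_1\cap B_2$ the second ideal is generated by
$$y^2-z\Big(x-\frac ez\Big)^2=G+2ex-\frac{e^2}z .\tag{6}$$
If $e^2=0$, the two ideals glue to a deformation $\xi_e$ of $f|_{B^*}$. Note that $\xi_0$ is the trivial deformation.

By a *change of coordinates* we mean an $R$-automorphism $\Theta$ of the germ of $\mathbf P^3\times\operatorname{Spec}R$ at $f(p)$ which reduces to the identity. Changes of coordinates act on the deformations of $f|_{B^*}$. They lift along small extensions, and they preserve the difference between two liftings.

**Lemma 2.1.** *Let $R'\to R$ be a small extension, let $e\in\mathfrak m_R$ satisfy $e^2=0$, and let $e'\in R'$ lift $e$. For every change of coordinates $\Theta$ one has*
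$$o(\Theta\xi_e)=\omega_p\otimes e'^2 .$$

*Proof.* By the last remark we may assume that $\Theta$ is the identity. The ideals (5), with $e'$ in place of $e$, lift $\xi_e$ on $B_1$ and $B_2$. We have $e'^2\in J$, and by (6) and $(*)$ the first lifting minus the second is $e'^2/(uv^2)$. ∎

The next proposition is a version of Whitney's stability of the pinch point [Wh] for the punctured germ.

**Proposition 2.2.** *After shrinking $B$, every deformation of $f|_{B^*}$ over $R$ has the form $\Theta\xi_e$, where $\Theta$ is a change of coordinates, $e\in\mathfrak m_R$ and $e^2=0$. If the deformation is lifted along a small extension, the pair $(\Theta,e)$ can be lifted with it.*

*Proof.* By induction on the length of $R$, it suffices to prove the second assertion. Let $\xi'$ be a lifting of $\Theta\xi_e$ to $R'$. After lifting $\Theta$ and applying its inverse, we may assume that $\xi'$ lifts $\xi_e$. Choose a lifting $e'$ of $e$. Since $\xi'$ exists and $\omega_p\ne0$, lemma 2.1 gives $e'^2=0$.

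So $\xi_{e'}$ is defined, and it differs from $\xi'$ by an element of
$$H^0(B^*,L)\otimes J=H^0(B,\mathcal O_B)\otimes J .$$
We have two ways of modifying $\xi_{e'}$ without changing its restriction to $R$. Let $j\in J$.

(i) We may replace $e'$ by $e'+j$, whose square is again zero. By $(*)$ this changes the deformation by the constant $2j$.

(ii) We may move the deformation by the change of coordinates $\mathrm{id}+j\theta$, where $\theta$ is a germ of vector field on $\mathbf P^3$ at $f(p)$. This changes it by $j\lambda(\theta)$.

Every holomorphic germ at $p$ can be written as
$$c+v^2a_1+va_2+ua_3,$$
where $c$ is a constant and the $a_i$ are functions of $u=x$ and $v^2=z$. By (3), this equals $c+\lambda(\theta)$ with $\theta=(a_1/2,\,-a_2/2,\,a_3)$. Hence modifications (i) and (ii) take $\xi_{e'}$ to $\xi'$. ∎

**Proposition 2.3.** *The deformation $\Theta\xi_e$ extends to a deformation of $f|_B$ if and only if $e=0$. The extension is then unique.*

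*Proof.* The structure sheaf of a deformation of $B$ is locally isomorphic to $\mathcal O_B\otimes R$. By Hartogs' theorem it is the direct image of its restriction to $B^*$, and the map to $\mathbf P^3$ is also determined by its restriction. This proves uniqueness.

We may assume that $\Theta$ is the identity. Clearly $\xi_0$ extends. Suppose that $\xi_e$ extends and that $e\ne0$. Replacing $R$ by $R/e\mathfrak m_R$, we still have $e\ne0$, and $R\to R/(e)$ is a small extension. By uniqueness, the extension of $\xi_e$ is trivial modulo $e$. So it has the form $f+e\theta$, where $\theta$ is a section of $f^*T_{\mathbf P^3}$ holomorphic at $p$. Its difference from $\xi_0$ is $e\lambda(\theta)$, which vanishes at $p$ by (3). But by $(*)$ the difference between $\xi_e$ and $\xi_0$ is the constant $2e$, a contradiction. ∎

## 3. Local Equations of Severi Varieties

We can now state the main result in its precise form.

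**Theorem 3.1.** *Let $S$ be any smooth surface of degree $d\ge12$ in $\mathbf P^3$, and let $Z$ be any singularity defined over $\mathbf Q$. For infinitely many $n$ there are an integer $\delta$ and a curve $C\in V_{n,\delta}(S)$ such that*
$$\widehat{\mathcal O}_{V_{n,\delta}(S),C}\simeq\mathbf C[[t_1,\dots,t_h]]/(\epsilon_1^2,\dots,\epsilon_\tau^2),$$
*where the equations $\epsilon_1=\dots=\epsilon_\tau=0$ define a germ of the same type as $Z$. In particular, the germ of $V_{n,\delta}(S)_{\rm red}$ at $C$ has the same type as $Z_{\rm red}$.*

We will deduce it from the following statement, which holds for all the curves of §1.

**Theorem 3.2.** *Let $Y$ be a smooth connected projective surface and $A$ a sufficiently ample divisor on it. Let $f$ and $C$ be as in §1, and put $P=\mathbf C[[t_1,\dots,t_h]]$ with $h=h^0(K+4A)$. There are elements $\epsilon_p$, $p\in\Sigma$, in the maximal ideal of $P$ such that:*

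*(i) the completed local ring of $V_{n,\delta}(S)$ at $C$ is $P/(\epsilon_p^2:\ p\in\Sigma)$;*

*(ii) the functor $\operatorname{Def}_f$ is prorepresented by $P/(\epsilon_p:\ p\in\Sigma)$.*

The proof compares three functors by means of the natural maps
$$\operatorname{Def}_f\longrightarrow\operatorname{Def}_{f^\circ}\overset{\rho}{\longrightarrow}\operatorname{Def}_\nu ,$$
where $\rho$ restricts the local equations to $S$. The first map is described by proposition 2.3. We will show that $\rho$ is an isomorphism. The difficulty is that $H^1(Y^\circ,L)$ is infinite dimensional when $\Sigma\neq\emptyset$, so it does not inject into $H^1(\Gamma,L|_\Gamma)$. However, by §2 the obstructions lie in a small subspace, and this subspace does inject.

Let $\Omega\subset H^1(Y^\circ,L)$ be the space of classes whose restriction to a small punctured bidisc around each $p\in\Sigma$ is a constant multiple $c_p\omega_p$ of $\omega_p$.

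**Lemma 3.3.** *(a) A class in $\Omega$ with $c_p=0$ for all $p$ is zero.*

*(b) The restriction map $\Omega\to H^1(\Gamma,L|_\Gamma)$ is injective.*

*Proof.* (a) By the Mayer–Vietoris sequence, such a class comes from $H^1(Y,L)$. This group is zero by proposition 1.3 (a).

(b) Suppose that $\omega\in\Omega$ restricts to zero on $\Gamma$. On $Y^\circ$ we have the exact sequence
$$0\to\mathcal O(K-(d-4)A)\overset{F}{\longrightarrow}L\to L|_\Gamma\to0 .$$
Hence $\omega=F\omega'$ for some $\omega'\in H^1(Y^\circ,\mathcal O(K-(d-4)A))$. Fix $p\in\Sigma$, take $s_p$ as in proposition 1.3 (b), and consider
$$s_p\,\omega'\in H^1(Y^\circ,\mathcal O(K)).$$

This class is represented by a closed form of type $(2,1)$ on $Y^\circ$. By Stokes' theorem, its integrals over small spheres around the points of $\Sigma$ have sum zero. Up to a universal nonzero constant, these integrals are the Grothendieck residues of the class ([GH], ch. 5, §1).

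Near a point $q\in\Sigma$ the section $F$ does not vanish. So in the coordinates (2) at $q$, the class $s_p\omega'$ is represented by the cocycle
$$c_q\,w_q\,s_p\ \frac{du\wedge dv}{uv^2},$$
where $w_q$ is a unit and $s_p$ is read in a local trivialization. Its residue is
$$c_q\,\frac{\partial(w_qs_p)}{\partial v}(q).$$
This is zero for $q\ne p$, and it is a nonzero multiple of $c_p$ for $q=p$. Therefore $c_p=0$. Since $p$ was arbitrary, $\omega=0$ by (a). ∎

**Proposition 3.4.** *The map $\rho:\operatorname{Def}_{f^\circ}\to\operatorname{Def}_\nu$ is an isomorphism of functors.*

*Proof.* We use induction on the length of the base ring. Let $R'\to R$ be a small extension with kernel $J$, assume that $\rho$ is bijective over $R$, and let $\xi\in\operatorname{Def}_{f^\circ}(R)$.

Restriction of local equations to $S$ induces the restriction map $L\to L|_\Gamma$ on differences of liftings. So $o(\rho\xi)$ is the restriction of $o(\xi)$ to $\Gamma$. By proposition 2.2 and lemma 2.1, $o(\xi)$ lies in $\Omega\otimes J$. By lemma 3.3 (b), it follows that $\xi$ lifts to $R'$ if and only if $\rho\xi$ does.

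When they lift, the two sets of liftings are torsors under $H^0(Y^\circ,L)\otimes J$ and $H^0(\Gamma,L|_\Gamma)\otimes J$. By proposition 1.3 (a), $\rho$ is a bijection between them. ∎

*Proof of theorem 3.2.* Let $\mathcal O$ be the completed local ring of $V_{n,\delta}$ at $C$. By propositions 1.2 and 3.4 it prorepresents $\operatorname{Def}_{f^\circ}$, whose tangent space is $H^0(Y,L)$. We may therefore write $\mathcal O=P/I$ with $I\subset\mathfrak m^2$, where $\mathfrak m$ is the maximal ideal of $P$.

Put $R_k=P/(I+\mathfrak m^k)$, and let $\xi^{(k)}$ be the universal deformation of $f^\circ$ over $R_k$. Apply proposition 2.2 at $p\in\Sigma$, successively along the small extensions $R_{k+1}\to R_k$. We obtain an element $e_p\in\mathcal O$ with $e_p^2=0$ such that, for every $k$, the germ of $\xi^{(k)}$ at $p$ is obtained from $\xi_{e_p}$ by a change of coordinates. Let $\epsilon_p\in\mathfrak m$ be a lifting of $e_p$. Then $\epsilon_p^2\in I$.

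To prove (i), put
$$I'=\mathfrak mI+(\epsilon_p^2:\ p\in\Sigma),\qquad R_k'=P/(I'+\mathfrak m^k).$$
The map $R_k'\to R_k$ is a small extension; call its kernel $J$. By lemma 2.1, the obstruction to lifting $\xi^{(k)}$ to $R'_k$ has germ $\omega_p\otimes\epsilon_p^2=0$ at each $p$. By lemma 3.3 (a) it vanishes.

Hence the projection $\mathcal O\to R_k$ lifts to a homomorphism $\mathcal O\to R_k'$. This homomorphism sends $t_i$ to $t_i+j_i$ with $j_i\in J$. For $g\in I$ we get, in $R'_k$,
$$0=g(t+j)=g(t),$$
because $g\in\mathfrak m^2$ and $\mathfrak mJ=0$. So $I\subset I'+\mathfrak m^k$ for all $k$, and $I=I'$ by Krull's theorem. By Nakayama's lemma the $\epsilon_p^2$ generate $I$, which proves (i).

By proposition 2.3, the map $\operatorname{Def}_f(R)\to\operatorname{Def}_{f^\circ}(R)$ is injective, and its image consists of the homomorphisms $\mathcal O\to R$ which kill all the $e_p$. So $\operatorname{Def}_f$ is prorepresented by $\mathcal O/(e_p: p\in\Sigma)$, which equals $P/(\epsilon_p:p\in\Sigma)$ by (i). ∎

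*Proof of theorem 3.1.* We use the following case of Vakil's theorem ([V], Main Theorem 1.1): *for every singularity $Z$ defined over $\mathbf Q$ there is a smooth complex projective surface $Y$, with very ample canonical bundle, whose versal deformation space has the same type as $Z$.*

Take such a surface and put $A=mK$, with $m$ so large that $A$ is sufficiently ample. We claim that the forgetful map from $\operatorname{Def}_f$ to the deformation functor of $Y$ is smooth.

A deformation of $f$ over $R$ consists of a deformation $Y_R$ of $Y$, a line bundle $A_R$ deforming $\mathcal O_Y(A)$, and four sections of $A_R$ deforming the given ones. Let $Y_{R'}$ be a lifting of $Y_R$ along a small extension. Write $A_R=\omega_{Y_R/R}^{\otimes m}\otimes\eta$. The bundle $\eta$ deforms the trivial bundle, so it is the exponential of a class in $H^1(\mathfrak m_R\mathcal O_{Y_R})$.

The modules $H^i(\mathcal O_{Y_{R'}})$ are free and commute with base change ([D], Théorème 5.5). Therefore
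$$H^1(\mathfrak m_{R'}\mathcal O_{Y_{R'}})\to H^1(\mathfrak m_R\mathcal O_{Y_R})$$
is surjective. So $\eta$ lifts to $Y_{R'}$, and hence so does $A_R$. The four sections lift because $H^1(\mathcal O_Y(A))=0$. This proves the claim.

It follows that the ring $P/(\epsilon_p:p\in\Sigma)$ of theorem 3.2 is a power series ring over the versal deformation ring of $Y$. Thus it has the same type as $Z$, and theorem 3.2 (i) gives the first assertion, with $n=m^2K^2$.

The ideals generated by the $\epsilon_p$ and by their squares have the same radical. For the rings in question, passing to the reduced ring commutes with completion and with adjoining power series variables. This gives the last assertion. ∎

**Corollary 3.5.** *Let $S$ be any smooth surface of degree $d\ge12$ in $\mathbf P^3$.*

*(a) For every $k$ there is an irreducible nodal curve on $S$ which lies on $k$ components of its Severi variety, all of different dimensions.*

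*(b) Some Severi variety of $S$ has a component which, with its reduced structure, is not normal.*

*(c) Some $V_{n,\delta}(S)_{\rm red}$ has a normal point which is not Cohen–Macaulay.*

*Proof.* Apply theorem 3.1. For (a), let $Z$ be a union of independent linear spaces of dimensions $1,\dots,k$. For (b), let $Z$ be a plane cusp. For (c), let $Z$ be the cone over a projectively normal abelian surface defined over $\mathbf Q$. ∎

**Example 3.6.** In the simplest case the equations of theorem 3.2 can be made explicit. Take $Y=\mathbf P^2$ and let $A$ be a conic, which is sufficiently ample. Then $X$ is Steiner's quartic, with three double lines and six pinch points. We have $h=h^0(\mathcal O_{\mathbf P^2}(5))=21$, while $\operatorname{Def}_f$ is smooth of dimension $23-8=15$. So the six series $\epsilon_p$ are part of a system of coordinates, and the completed local ring of $V_{4,3d}(S)$ at $C$ is
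$$\mathbf C[[t_1,\dots,t_{21}]]/(t_1^2,\dots,t_6^2).$$

**Remark 3.7.** The functor $\operatorname{Def}_{f^\circ}$ does not involve $S$. By proposition 3.4, the formal germ of the Severi variety at $X\cap S$ is therefore the same for all smooth surfaces $S$ of degree at least $12$ which are transversal to $X$ as in proposition 1.1. Some lower bound on the degree is necessary in theorem 3.1, since all Severi varieties are smooth for $d\le4$.
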